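# The Kobayashi metric and the Julia-Wolff-Carathéodory theorem in pseudoconvex domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every smoothly bounded pseudoconvex domain of finite type in $\mathbb C^n$ the distance $\delta$ from the boundary satisfies a uniform Harnack inequality along analytic disks. It follows that the Kobayashi metric in the normal direction has exact order $1/\delta$, and that the Kobayashi distance from a base point has exact order $\log(1/\delta)$. We deduce a Julia lemma and a Julia-Wolff-Carathéodory theorem for holomorphic maps between any two such domains, and for maps from a polydisk into such a domain. The main tool is an estimate for almost plurisubharmonic polynomials along analytic disks, with constants independent of the coefficients.

## 0. Introduction

A holomorphic self-map of the unit disk $\Delta$ need not have a limit, let alone a derivative, at a prescribed boundary point. It has both if it approaches the boundary fast enough along a single sequence:

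**Theorem 0.1:** (Julia, Wolff, Carathéodory) *Let $f\in\operatorname{Hol}(\Delta,\Delta)$ and $x\in\partial\Delta$. If $\alpha=\liminf_{\zeta\to x}(1-|f(\zeta)|)/(1-|\zeta|)$ is finite, then $f$ has a non-tangential limit $y\in\partial\Delta$ at $x$, and $f'$ has non-tangential limit $\alpha\bar xy$.*

Rudin [R] extended this result to balls, and Abate to strongly convex domains, strongly pseudoconvex domains and polydisks [A1, A2, A3]. In [A3] he proposed that such a theorem should hold in any class of domains whose Kobayashi geometry is sufficiently well understood. After work of Abate and Tauraso [A-T], Arosio and Fiacchi [A-F] carried this out for convex domains of finite type. In all these results the target is, at least locally, biholomorphic to a convex domain. Our purpose is to remove convexity.

By a *domain of finite type* we mean a bounded pseudoconvex domain $D\subset\mathbb C^n$ with $C^\infty$ boundary of finite type in the sense of D'Angelo [D]. We denote by $\kappa_D$ and $k_D$ its Kobayashi metric and distance (see [J-P]), and by $\delta$ the euclidean distance from $\partial D$. We fix a smooth defining function $\rho$ with $\|\nabla\rho\|=1$ on $\partial D$, and put
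$$\partial\rho_z(v)=\sum_j\frac{\partial\rho}{\partial z_j}(z)v_j,\qquad \mathcal L\rho_z(v)=\sum_{i,j}\frac{\partial^2\rho}{\partial z_i\partial\bar z_j}(z)v_i\bar v_j .$$

To bound the normal component of the derivative of a map into $D$ one needs the estimate
$$\kappa_D(z;v)\ge c\,|\partial\rho_z(v)|/\delta(z).\tag{0.1}$$
It is known for special classes, among them smooth convex domains, strongly pseudoconvex domains [G], domains of finite type in $\mathbb C^2$ [Cat], and those of Levi corank one [Ch2]. For general smooth pseudoconvex domains there are bounds with smaller powers of $1/\delta$ [Fu, P-Z], but (0.1) is false, by an example of infinite type due to Fornæss and Lee [F-L].

The behavior of the metric in arbitrary domains of finite type is Problem 7.5.2 of [B-F-G-K]. Cho [Ch1] proved the lower bound $c\|v\|/\delta^\varepsilon$ for some $\varepsilon>0$. The closest earlier result is the recent theorem of Edigarian [E1] that these domains are Kobayashi complete, whereas smooth pseudoconvex domains in general are not. He also showed in [E2] that Gromov hyperbolicity, a main tool of [A-F], can fail even with real-analytic boundary. To our knowledge (0.1) has remained open for domains of finite type. We obtain it from the following result, where $\omega=k_\Delta$.

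**Theorem 0.2:** *Let $D$ be a domain of finite type. There are constants $C,C_1,C_2,\dots$ such that every $\varphi\in\operatorname{Hol}(\Delta,D)$ satisfies*
$$\|\nabla^j(\rho\circ\varphi)(0)\|\le C_j\,\delta(\varphi(0))\qquad(j\ge1),\tag{0.2}$$
$$\delta(\varphi(\zeta))\le C\,e^{2\omega(\zeta,\zeta')}\,\delta(\varphi(\zeta'))\qquad(\zeta,\zeta'\in\Delta).\tag{0.3}$$

The exponent in (0.3) is the one in Harnack's inequality for positive harmonic functions, and it is already optimal for $D=\Delta$.

**Theorem 0.3:** *Let $D$ be a domain of finite type. There is $c>0$ such that for all $z,w\in D$ and $v\in\mathbb C^n$*
$$\kappa_D(z;v)\ge c\left(\frac{|\partial\rho_z(v)|}{\delta(z)}+\frac{|\mathcal L\rho_z(v)|^{1/2}}{\delta(z)^{1/2}}\right),\qquad k_D(z,w)\ge c\left|\log\frac{\rho(z)}{\rho(w)}\right| .$$

The upper bounds $\kappa_D(z;v)\le\|v\|/\delta(z)$ and $k_D(z_0,z)\le\frac12\log(1/\delta(z))+C$ are standard. Thus near the boundary the metric in the normal direction is comparable to $1/\delta$, and $k_D(z_0,\cdot)$ is comparable to $\log(1/\delta)$.

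To state the Julia-Wolff-Carathéodory theorem we need approach regions. Let $\mathbb H=\{\operatorname{Re}\zeta>0\}$, let $\nu_x$ be the outer unit normal at $x\in\partial D$, and fix $a$ so large that
$$\psi_x(\zeta)=x-\frac{\zeta}{1+a\zeta}\,\nu_x\tag{0.4}$$
maps $\mathbb H$ into $D$ for every $x$. Following Krantz [Kr], the *Korányi region* $K(x,M)$ is the set of points at Kobayashi distance less than $M$ from $\psi_x((0,1])$. A function is *$K$-bounded* if it is bounded in each $K(x,M)$, and a *$K$-limit* is a limit as $z\to x$ within each $K(x,M)$.

A sequence $z_i\to x$ is *restricted* if $k_D(z_i,\psi_x(\zeta_i))\to0$ for some $\zeta_i\to0$ non-tangentially in $\mathbb H$. This is the sequential form of the special restricted curves of [A1, A3]. A *restricted $K$-limit* is a common limit along all restricted sequences. Primes will refer to the target domain.

**Theorem 0.4:** *Let $f\colon D\to D'$ be a holomorphic map between domains of finite type, of any dimensions. Let $x\in\partial D$ be such that*
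$$\alpha=\liminf_{z\to x}\frac{\delta'(f(z))}{\delta(z)}<+\infty.\tag{0.5}$$
*Then $\alpha>0$, and $f$ has a $K$-limit $y\in\partial D'$ at $x$. Moreover, the following functions are $K$-bounded and have the indicated restricted $K$-limits at $x$:*

(i) $\ \delta'(f(z))/\delta(z)\to\alpha$;

(ii) $\ 2\,\partial\rho'_{f(z)}(df_z\nu_x)\to\alpha$;

(iii) $\ \delta(z)\,\mathcal L\rho'_{f(z)}(df_z\nu_x)\to0$;

(iv) $\ \displaystyle\sup_{v\ne0}\frac{|\partial\rho'_{f(z)}(df_zv)-\alpha\,\partial\rho_z(v)|}{\delta(z)\,\kappa_D(z;v)}\to0$;

(v) $\ \displaystyle\sup_{v\ne0}\frac{\big[\mathcal L\rho'_{f(z)}(df_zv)-\alpha\,\mathcal L\rho_z(v)\big]^+}{\delta(z)\,\kappa_D(z;v)^2}\to0$.

Parts (ii)–(v) correspond to the four blocks of the Jacobian matrix in Rudin's theorem. Normal components are taken at $f(z)$ rather than at $y$; without convexity this is unavoidable (Remark 5.1).

We now describe the proof of Theorem 0.2. Along a disk centered at depth $\delta$ we can replace $\rho/\delta$ by a Taylor polynomial of fixed degree, and write it as a signed sum of squares, as in [D]. The sum is bounded on average, but the single squares may be very large. Classical polynomial inequalities therefore lose a power of $\log(1/\delta)$. The obstruction comes from the hyperbolic elements of the pseudo-unitary group preserving the sum.

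In Section 1 we show that pseudoconvexity excludes hyperbolic symmetries of the limits of the graphs of our polynomials, and we make this quantitative. The reduction to stabilizers is inspired by the cocycle reduction lemma of [Z] and by closing lemmas in homogeneous dynamics. In Section 2 a Wronskian argument in the style of Bloch and Cartan [Car] then bounds the squares one at a time. Theorems 0.2 and 0.3 are proved in Section 3, Julia's lemma in Section 4, and Theorem 0.4 in Section 5. Section 6 treats maps defined in a polydisk.

## 1. Admissible systems and their limits

Fix integers $n,d\ge1$ and a number $A\ge1$. Let $N$ be the dimension of the space of holomorphic polynomials of degree at most $d$ on $\mathbb C^n$, and fix signs $\sigma_1,\dots,\sigma_N=\pm1$. A system $p=(p_1,\dots,p_N)$ of such polynomials is *admissible* if $u=u_p=\sum\sigma_j|p_j|^2$ satisfies
$$\mathcal Lu_z(v)\ge-A\big((1+|u(z)|)\|v\|^2+|\partial u_z(v)|\,\|v\|\big)\qquad(\|z\|<2,\ v\in\mathbb C^n).\tag{1.1}$$
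No bound is imposed on the coefficients.

Fix $1\le k\le N$. Let $Q(y,y')=\sum_{j\le k}\sigma_jy_j\overline{y'_j}$, and denote by $Q$ also the matrix of this form. Let $G\subset GL(k,\mathbb C)$ be the group preserving $Q$. Every $\gamma\in G$ satisfies $|\det\gamma|=1$ and $\|\gamma^{-1}\|=\|\gamma\|$. The group acts on the first $k$ components of a system without changing $u_p$.

In this section $C$ denotes constants depending only on $n,d,A$. The parameter $K$ is always at least $2$, so constant factors can be absorbed into $K^C$.

Besides the Tarski-Seidenberg theorem and semialgebraic selection, we use two standard facts (see [B-C-R] and [Y-C, Chapter 4]).

* A finite semialgebraic function on a half-line grows at most polynomially at infinity.
* In a semialgebraic family of subsets of a fixed ball, the relation of lying in one connected component of a given member is semialgebraic. Two such points are joined in that member by a semialgebraic path of uniformly bounded length.

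Write the points of $\mathbb C^{N+n}\subset\mathbb P^{N+n}$ as $(y,w,z)\in\mathbb C^k\times\mathbb C^{N-k}\times\mathbb C^n$, and let $GL(k,\mathbb C)$ act on $y$. Chow forms identify the effective cycles of dimension $n$ and degree $d^n$ in $\mathbb P^{N+n}$ with the points of a projective variety. The group acts on Chow forms through a rational linear representation. Membership of a point in the support $|Z|$ of a cycle $Z$ is an algebraic condition, and $|Z|$ depends continuously on $Z$ for the Hausdorff distance (see [G-K-Z, Chapter 4] and [Či]).

By Bézout's theorem the graph $X_p=\{(p(z),z)\}$ has degree at most $d^n$. Adding linear subspaces at infinity to its closure, we get a cycle $Z$ of degree $d^n$ with $|Z|\cap\mathbb C^{N+n}=X_p$. Any such cycle is said to *represent* $p$. Let $\mathcal Z$ be the closure, in the usual topology, of the set of cycles representing admissible systems. It is compact, semialgebraic and $G$-invariant. For the chordal distance we have
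$$\operatorname{dist}(\gamma Z,\gamma Z')\le(2\|\gamma\|)^C\operatorname{dist}(Z,Z')\qquad(\gamma\in G).\tag{1.2}$$

Put $q=kd^n+1$. Let $\mathcal U$ be the set of $Z\in\mathcal Z$ whose support contains points $(y_i,w_i,z_i)$, $i=1,\dots,q$, with $\|z_i\|<2$ and any $k$ of the $y_i$ linearly independent. Let $\mathcal U_K$ be the subset where these points can be chosen with $\|y_i\|,\|w_i\|\le K$, $\|z_i\|\le1$, and all determinants of $k$ of the $y_i$ at least $1/K$ in modulus.

The set $\mathcal U$ is open in $\mathcal Z$, and the $\mathcal U_K$ form an increasing semialgebraic family of compact subsets of $\mathcal U$. Hence there is a constant $a_*$ such that
$$\operatorname{dist}(\mathcal U_K,\mathcal Z\setminus\mathcal U)\ge K^{-a_*}.\tag{1.3}$$
Distances from the empty set are understood to be infinite.

The next lemma is where (1.1) is used.

**Lemma 1.1:** *If $Z\in\mathcal U$ and $\gamma\in G$ fixes $Z$, then all eigenvalues of $\gamma$ have modulus one.*

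*Proof:* Let $U(y,w)=Q(y,y)+\sum_{j>k}\sigma_j|w_{j-k}|^2$, so that $U=u_p$ on $X_p$. By (1.1),
$$\mathcal L(e^{u})(v)\ge-e^u\big(A(1+|u|)+A^2/4\big)\|v\|^2 .$$
So for every $T$ there is $C_T$ such that $\Psi_T=e^U+C_T\|z\|^2$ is plurisubharmonic on $X_p\cap O_T$ for all admissible $p$, where $O_T=\{U<T,\ \|z\|<2\}$.

This property passes to the regular part of $|Z|\cap O_T$. Indeed, near a regular point choose coordinates $(s,t)$ in a polydisk so that $|Z|=\{t=0\}$. If cycles representing $p^i$ converge to $Z$, then in this polydisk $X_{p^i}$ is eventually non-empty and contained in arbitrarily small neighborhoods of $\{t=0\}$. It is therefore a finite branched covering of the $s$-polydisk. The maximum of $\Psi_T$ on the fiber over $s$ is plurisubharmonic in $s$, and converges uniformly to $\Psi_T(s,0)$.

Let $S$ act as multiplication by $\log|\mu|$ on the generalized eigenspace $E_\mu$ of $\gamma$. Since $Q(E_\mu,E_{\mu'})=0$ unless $\mu\overline{\mu'}=1$, we have $e^{tS}\in G$ for real $t$.

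The stabilizer of $Z$ in $GL(k,\mathbb C)$ is a complex algebraic group. It thus contains the Zariski closure of the group generated by the semisimple part of $\gamma$. This closure is the diagonal group defined by the multiplicative relations among the eigenvalues. As $\prod\mu^{m_\mu}=1$ implies $\sum m_\mu\log|\mu|=0$, it contains $e^{\tau S}$ for all $\tau\in\mathbb C$.

Take a regular point $(y,w,z)$ of $|Z|$ with $\|z\|<2$. The entire curve $\tau\mapsto(e^{\tau S}y,w,z)$ lies in the regular part of $|Z|$. Along it $U$ is bounded, because $e^{(\operatorname{Re}\tau)S}$ preserves $Q$ and $e^{i(\operatorname{Im}\tau)S}$ is bounded. For large $T$, then, $\Psi_T$ is bounded and subharmonic along the curve, hence constant. So $Q(e^{\tau S}y,e^{\tau S}y)$ is constant, and differentiation gives $Q(Sy,y)=0$.

The support $|Z|$ has at most $d^n$ irreducible components. One of them, $Y$, therefore contains $k$ of the points in the definition of $\mathcal U$. Choose a small connected open set $Y_0\subset Y\cap\mathbb C^{N+n}$ of regular points of $|Z|$ with $\|z\|<2$. By irreducibility, the $y$-coordinates of the points of $Y_0$ span $\mathbb C^k$. Polarization gives $Q(Sy,y')=0$ for any two points of $Y_0$, and hence $S=0$. ∎

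Groups with this spectral property were studied in [C-G]. We need a growth bound that is uniform in the group.

**Lemma 1.2:** *Let $H\subset GL(k,\mathbb C)$ be a group all of whose elements have only eigenvalues of modulus one. If $h_1,\dots,h_l\in H$, $l\le K$ and $\|h_i\|\le K$, then $\|h_1\cdots h_l\|\le K^C$.*

*Proof:* On each irreducible quotient of a composition series, the image of $H$ has bounded traces and, by Burnside's theorem, spans the full matrix algebra. It is therefore bounded, and preserves a hermitian product. So in some basis $H$ is block triangular with unitary diagonal blocks. Rescaling the blocks, we find $T$ with $\|Th_iT^{-1}\|\le1+1/K$ for all $i$. By the singular value decomposition, after a unitary change of basis we may take $T=\operatorname{diag}(t_1,\dots,t_k)$ with $t_1\ge\dots\ge t_k>0$.

Put $R=kK^2$. Define a diagonal matrix $T'$ by replacing every ratio $t_j/t_{j+1}>R^2$ by $R$ and keeping the other consecutive ratios. The altered ratios divide the indices into clusters. The corresponding diagonal blocks of $T'h_iT'^{-1}$ agree with those of $Th_iT^{-1}$. The entries below these blocks are at most $K/R$, by comparison with $h_i$. Those above are at most $2/R$, by comparison with $Th_iT^{-1}$.

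Hence $\|T'h_iT'^{-1}\|\le1+2/K$. Since $\|T'\|\,\|T'^{-1}\|\le R^{2k}$, the product has norm at most $e^2R^{2k}$. ∎

Let $\mathcal Z_j$ be the set of $Z\in\mathcal Z$ whose stabilizer in $G$ has real dimension at least $j$. It is compact, semialgebraic and invariant. For $0<t\le1/2$ put
$$\mathcal Z_j(t)=\{Z\in\mathcal Z_j\mid\operatorname{dist}(Z,\mathcal Z_{j+1})\ge t\}.$$

**Lemma 1.3:** *If $Z$ and $Z'$ lie in the same connected component of $GZ\cap\mathcal Z_j(t)$, then $Z'=bZ$ for some $b\in G$ with $\|b\|\le t^{-C}$.*

*Proof:* Let $\beta(t)$ be the supremum, over all such pairs, of the least possible $\|b\|$. This function is semialgebraic and non-increasing, so it suffices to show that it is finite.

Join $Z$ to $Z'$ in $GZ\cap\mathcal Z_j(t)$ by a semialgebraic path $Z(s)$ of length at most $C$. By semialgebraic selection the path lifts piecewise to $G$. Hence, except at finitely many points, $\dot Z(s)=S(s)\cdot Z(s)$ with $S(s)$ in the Lie algebra of $G$.

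The linear map $S\mapsto S\cdot Z$ has constant rank as $Z$ varies in the compact set $\mathcal Z_j(t)$. So the solution of least norm satisfies $\|S(s)\|\le C(t)\|\dot Z(s)\|$. Solve $\dot b=Sb$ with initial value $I$. By uniqueness $b(s)Z=Z(s)$, and Gronwall's inequality bounds $\|b(s)\|$ in terms of $t$ only. ∎

**Proposition 1.4:** *Let $Z\in\mathcal Z$, and let $\gamma$ be a continuous path in $G$ defined on a compact interval of length at most $K$. Assume that $\gamma(t)^{-1}Z\in\mathcal U_K$ for all $t$, and that $\|\gamma(s)^{-1}\gamma(t)\|\le K$ for $|s-t|\le1$. Then $\|\gamma(s)^{-1}\gamma(t)\|\le K^C$ for all $s,t$.*

*Proof:* Put $Z_t=\gamma(t)^{-1}Z$. We shall choose exponents $a_j\ge\max(a_*,1)$ by descending induction, starting from $j=\dim G+1$. They depend only on $n,d,A$.

Let $j$ be the largest index such that $\operatorname{dist}(Z_{t_0},\mathcal Z_j)<K^{-a_j}$ for some $t_0$. It exists because $\mathcal Z_0=\mathcal Z$. Choose $Z^*\in\mathcal Z_j$ at distance less than $K^{-a_j}$ from $Z_{t_0}$. By (1.3) we have $Z^*\in\mathcal U$. By Lemma 1.1, its stabilizer $H\subset G$ satisfies the hypothesis of Lemma 1.2. Replacing $Z$ by $Z_{t_0}$, we may assume $\gamma(t_0)=I$.

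Let $J$ be the largest interval containing $t_0$ on which $\|\gamma(t)\|\le K^{m_j}$, where $m_j$ will depend only on $a_{j+1}$. If $a_j$ is large enough in terms of $m_j$ and $a_{j+1}$, then (1.2) gives
$$\operatorname{dist}(\gamma(t)^{-1}Z^*,Z_t)\le\tfrac12K^{-a_{j+1}}\qquad(t\in J).$$
By the maximality of $j$, the path $\gamma(t)^{-1}Z^*$ stays in $\mathcal Z_j(\frac12K^{-a_{j+1}})$ for $t\in J$. Lemma 1.3 allows us to write
$$\gamma(t)=h_tb_t,\qquad h_t\in H,\qquad\|b_t\|\le K^{Ca_{j+1}},\qquad h_{t_0}=I .$$
For $s,t\in J$ with $|s-t|\le1$ we get $\|h_s^{-1}h_t\|\le K^{1+2Ca_{j+1}}$. Each $h_t$ is a product of at most $K+1$ such elements. By Lemma 1.2, $\|\gamma(t)\|\le K^{C'a_{j+1}}$ on $J$, with $C'$ independent of $m_j$ and $a_j$.

Choose $m_j>C'a_{j+1}$, and then $a_j$ as required above. By continuity, $J$ is the whole interval. ∎

We shall use the proposition in the following form.

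**Corollary 1.5:** *Let $p$ be admissible, and let $(y_i,w_i,z_i)\in X_p$, $i=1,\dots,l$, where $q\le l\le K$, $\|w_i\|\le K$ and $\|z_i\|\le1$. Assume that within every set of $q$ consecutive indices*
$$|Q(y_i,y_j)|\le K,\qquad|\det(y_{i_1},\dots,y_{i_k})|\ge1/K\quad(i_1<\dots<i_k).$$
*Then there is $\gamma\in G$ such that $\|\gamma^{-1}y_i\|\le K^C$ for all $i$.*

*Proof:* For $i\le l-q+1$ let $Y_i$ be the matrix with columns $y_i,\dots,y_{i+k-1}$. The hermitian matrix $Y_i^*QY_i$ has the signature of $Q$, and both it and its inverse have norm at most $K^C$. So it equals $b_i^*Qb_i$ with $\|b_i^{\pm1}\|\le K^C$, and $\gamma_i=Y_ib_i^{-1}\in G$.

For $i\le j<i+q$, the $Q$-products of $\gamma_i^{-1}y_j$ with the columns of $b_i$ are bounded by $K$. Hence $\|\gamma_i^{-1}y_j\|\le K^C$. If $Z$ represents $p$, it follows that $\gamma_i^{-1}Z\in\mathcal U_{K^C}$ and $\|\gamma_i^{-1}\gamma_{i+1}\|\le K^C$.

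By the polar decomposition, every $g\in G$ is joined to $I$ by a path in $G$ of elements of norm at most $\|g\|$. We can therefore interpolate the $\gamma_i$ by a path satisfying the hypotheses of Proposition 1.4, with $K^C$ in place of $K$. Then $\gamma=\gamma_1$ has the required property. ∎

## 2. A Harnack principle for polynomials

Let $B^n$ be the unit ball and $\Delta_r=\{|\zeta|<r\}$. Fix $0<\eta\le1$. Integrals over disks are taken with respect to area.

**Theorem 2.1:** *For every $B\ge1$ there are $r,C>0$, depending only on $n,d,A,\eta,B$, with the following property. If $p$ is admissible, $\varphi\in\operatorname{Hol}(\Delta,B^n)$ and $\int_\Delta|u_p\circ\varphi|^\eta\le B$, then*
$$u_p=\sum_{j=1}^N\pm|\tilde p_j|^2$$
*for polynomials $\tilde p_j$ such that $|\tilde p_j\circ\varphi|\le C$ on $\Delta_r$. In particular, each derivative of $u_p\circ\varphi$ at $0$ is bounded independently of $p$ and $\varphi$.*

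*Remark 2.1:* Admissibility is essential. For $\lambda>0$ take $u=4e^{2\lambda}\operatorname{Re}(z_1\bar z_2)$ and $\varphi(\zeta)=\frac12e^{-\lambda}(e^{\lambda\zeta},e^{-\lambda\zeta})$. Then $u\circ\varphi=\cos(2\lambda\operatorname{Im}\zeta)$.

We first prove two one-variable lemmas of a classical kind (compare [Car]).

**Lemma 2.2:** *Let $W\in\operatorname{Hol}(\Delta,\overline\Delta)$ and $|\zeta_0|\le2/3$. Every interval of length $\theta$ in $[0,1-\theta]$ contains an $s$ such that $|W|\ge|W(\zeta_0)|^{C/\theta^2}$ on $|\zeta|=s$, where $C$ is an absolute constant.*

*Proof:* We may assume $W(\zeta_0)\ne0$. Write $-\log|W|=h+\sum_bg(\cdot,b)$. Here $h\ge0$ is harmonic, $b$ runs over the zeros of $W$, and $g(\zeta,b)=\log|(1-\bar b\zeta)/(\zeta-b)|$. We have $h\le Ch(\zeta_0)/\theta$ for $|\zeta|\le1-\theta$, and $g(\zeta,b)\le g(|\zeta|,|b|)$. Furthermore
$$\int_0^{1-\theta}g(s,|b|)\,ds\le C\,\frac{1-|b|}{\theta}\le C'\,\frac{g(\zeta_0,b)}{\theta}.$$
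Indeed, the integral is always bounded by an absolute constant, and when $1-|b|<\theta/2$ the integrand is at most $4(1-|b|)/\theta$. Now sum over $b$ and average over the given interval. ∎

**Lemma 2.3:** *Let $g_1,\dots,g_k$ be holomorphic near $\overline{\Delta_4}$, orthonormal on the unit circle, and with mean square at most $e^\ell$ on $|\zeta|=4$, where $\ell\ge1$. Then their Wronskian has modulus at least $e^{-C\ell}$ at some point of $\overline{\Delta_2}$, with $C$ depending only on $k$.*

*Proof:* The $g_i$ and their first $k$ derivatives are bounded by $e^{C\ell}$ on $\Delta_3$. Let $W_j$ be the Wronskian of $g_1,\dots,g_j$, and let $m_j=\max_{\overline{\Delta_2}}|W_j|$. Clearly $m_1\ge1$.

Assume $m_{j-1}\ge e^{-C\ell}$. By Lemma 2.2, $|W_{j-1}|\ge e^{-C\ell}$ on some circle $|\zeta|=s\in[1,2]$. Let $\Phi$ be the Wronskian matrix of $g_1,\dots,g_{j-1}$, and on this circle define the vector $c(\zeta)$ by
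$$\Phi c=(g_j,\dots,g_j^{(j-2)})^T.$$
Differentiation gives $\Phi c'=(0,\dots,0,W_j/W_{j-1})^T$, so $\|c'\|\le e^{C\ell}m_j$. Therefore
$$\Big|g_j-\sum_{i<j}c_i(s)g_i\Big|\le e^{C\ell}m_j$$on the circle, and hence inside it. By orthonormality, $e^{C\ell}m_j\ge1$. ∎

**Proposition 2.4:** *Let $p,\varphi$ be as in Theorem 2.1, and assume in addition that $|p_j\circ\varphi|\le B$ for $j>k$. Put $F=(p_1,\dots,p_k)\circ\varphi$. Then for some $\gamma\in G$ one component of $\gamma F$ is bounded by $B'$ on $\Delta_{r'}$, where $B'$ and $r'>0$ depend only on $n,d,A,\eta,B$.*

*Proof:* Put $V(\zeta,\xi)=Q(F(\zeta),F(\xi))$ and $v(\zeta)=V(\zeta,\zeta)$, so that $\int_\Delta|v|^\eta\le C$. If $F=\sum c_j\zeta^j$, set
$$\Gamma(r)=\frac1{2\pi}\int_0^{2\pi}F(re^{it})F(re^{it})^*\,dt=\sum_jc_jc_j^*\,r^{2j}.$$
Let $\tau\in(0,1/16)$ be a number to be fixed at the end. The constants $C$ below do not depend on $\tau$.

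*Step 1: normalization.* Every positive definite matrix $\Gamma$ can be made diagonal by a transformation $\Gamma\mapsto\gamma\Gamma\gamma^*$ with $\gamma\in G$. This is the simultaneous diagonalization of two hermitian forms, one of which is definite.

If $\det\Gamma(\tau)=0$, apply this to $\Gamma(\tau)+tI$ with $t>0$ so small that the determinant is less than $1$. Otherwise apply it to $\Gamma(\tau)$. If some diagonal entry is at most $1$, as must happen in the first case, then a component of $\gamma F$ is bounded by $2$ on $\Delta_{\tau/2}$ and we are done. So, replacing $F$ by $\gamma F$, we may assume $\Gamma(\tau)\ge I$.

For $r\ge\tau$ put $L(r)=\log\det\Gamma(r)$. Then $L\ge0$, $L$ is increasing, and $I\le\Gamma(r)\le e^{L(r)}I$. It suffices to prove $L(1/2)\le C$.

By the Cauchy-Binet formula, $\det\Gamma(r)$ is a power series with non-negative coefficients. Hence $L$ is convex in $\log r$, and
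$$\ell:=1+L(4\tau)-L(\tau)\le1+\frac{\log4}{\log(1/(2\tau))}\,L(1/2).\tag{2.1}$$
Let $W$ be the Wronskian of the components of $F$. Apply Lemma 2.3 to $\Gamma(\tau)^{-1/2}F(\tau\zeta)$, whose Wronskian is $\tau^{k(k-1)/2}e^{-L(\tau)/2}W(\tau\zeta)$. We obtain a point $\zeta_0$ with
$$|\zeta_0|\le1/8,\qquad|W(\zeta_0)|\ge e^{-C\ell}.\tag{2.2}$$

*Step 2: bounds near the diagonal.* Take $1/2\le r<R\le3/4$, and put
$$\theta=(R-r)/4,\qquad P=(2+L(R))/\theta .$$
Let $F_m$ be the Taylor polynomial of $F$ of degree $m$, and define $V_m,v_m$ accordingly. Since $\|c_j\|^2R^{2j}\le ke^{L(R)}$, on $\overline{\Delta_{r+3\theta}}\times\overline{\Delta_{r+3\theta}}$ we have
$$|V-V_m|\le2k\,\theta^{-2}e^{L(R)-m\theta}.$$
This is at most $1$ for $m=\lceil CP^2\rceil$. In particular $\int_{\Delta_{r+3\theta}}|v_m|^\eta\le C$.

By Markov's inequality on a disk [Ke], differentiating a polynomial of degree at most $2m$ in two real variables multiplies its maximum on $\overline{\Delta_{r+3\theta}}$ by at most $Cm^2$. Thus $|v_m|\ge\frac12\max|v_m|$ on a set of area at least $m^{-4}/C$, and so $\max|v_m|\le P^C$. The same inequality gives
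$$|V_m(\zeta,\xi)|=\Big|\sum_j\frac{\partial^jv_m}{\partial\zeta^j}(\xi)\frac{(\zeta-\xi)^j}{j!}\Big|\le P^Ce^{Cm^2|\zeta-\xi|}.$$
Consequently
$$|V(\zeta,\xi)|\le P^C\qquad(\zeta,\xi\in\Delta_{r+3\theta},\ |\zeta-\xi|\le m^{-2}).\tag{2.3}$$

Consider the holomorphic function
$$E(\zeta_1,\dots,\zeta_k)=\frac{\det(F(\zeta_1),\dots,F(\zeta_k))}{\prod_{i<j}(\zeta_j-\zeta_i)},\qquad E(\xi,\dots,\xi)=\frac{W(\xi)}{\prod_{j<k}j!}.$$
The squared modulus of its numerator is $|\det(V(\zeta_i,\zeta_j))|$. For $|\xi|\le r+2\theta$, use (2.3) on the torus $|\zeta_j-\xi|=j/(2km^2)$. By the maximum principle,
$$|E|\le P^C\quad\text{for }\max_j|\zeta_j-\xi|\le1/(2km^2).\tag{2.4}$$
In particular $|W|\le P^C$ on $\Delta_{r+2\theta}$.

*Step 3: a global bound on one circle.* By (2.2) and Lemma 2.2 there is $s\in[r,r+\theta]$ such that
$$|W|\ge1/K\quad\text{on }|\zeta|=s,\qquad K=\exp\big(C\theta^{-2}(\ell+\log P)\big).$$
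By (2.4) and Cauchy's estimates, there is a constant $C_0$ such that $|E|\ge K^{-C}$ whenever all the $\zeta_j$ are within $K^{-C_0}$ of one point of this circle. We may assume $2K^{-C_0}\le m^{-2}$.

Take $l=\lceil2\pi qK^{C_0}\rceil$ equally spaced points $\xi_1,\dots,\xi_l$ on the circle, in cyclic order. Any $q$ consecutive ones are within $K^{-C_0}$ of each other, and their mutual distances are at least $1/l$. So the points $(p(\varphi(\xi_i)),\varphi(\xi_i))$ satisfy the hypotheses of Corollary 1.5, with $K^C$ in place of $K$. We get $\gamma\in G$ with $\|\gamma^{-1}F(\xi_i)\|\le K^C$ for all $i$.

For any other $\zeta$ on the circle, (2.3) bounds the $Q$-products of $\gamma^{-1}F(\zeta)$ with $k$ neighboring vectors $\gamma^{-1}F(\xi_i)$. Their determinant is at least $K^{-C}$ in modulus. Hence $\|\gamma^{-1}F\|\le K^C$ on the whole circle. As $|\det\gamma|=1$, this yields $\det\Gamma(s)\le K^C$. Therefore
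$$L(r)\le C\theta^{-2}\Big(\ell+\log\frac{2+L(R)}{\theta}\Big)\le\frac1{32}L(R)+C\theta^{-4}\ell,\tag{2.5}$$
where we used $\log t\le\sqrt t$.

*Step 4: conclusion.* Put $r_i=3/4-2^{-i-2}$ for $i\ge0$. By (2.5),
$$L(r_i)\le L(r_{i+1})/32+C16^i\ell .$$
Since $L(3/4)$ is finite, iteration gives $L(1/2)\le C_*\ell$, with $C_*$ independent of $\tau$. Choose $\tau$ so that $C_*\log4/\log(1/(2\tau))\le1/2$. Then (2.1) gives $L(1/2)\le2C_*$. ∎

*Proof of Theorem 2.1:* Apply Proposition 2.4 with $k=N$. Move the bounded component, together with its sign, to the $k$-th place. Replace $\varphi(\zeta)$ by $\varphi(r'\zeta)$, and $B$ by $\max(B',B/r'^2)$. The hypotheses of the proposition now hold for $k-1$. After $N$ steps all the components are bounded. ∎

## 3. The Kobayashi metric

Let $D$ be a domain of finite type. Constants now depend on $D$ and $\rho$. We need two known results. By Cho [Ch1], for some $\varepsilon\in(0,1)$,
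$$\kappa_D(z;v)\ge c\|v\|/\delta(z)^\varepsilon .\tag{3.1}$$
By Diederich and Fornæss [D-F], there is a defining function $\rho_0$ such that $-(-\rho_0)^\varepsilon$ is plurisubharmonic in $D$ for some $\varepsilon\in(0,1)$. Both statements persist when $\varepsilon$ decreases, so we use a common value.

Pseudoconvexity also gives, in a neighborhood of $\overline D$,
$$\mathcal L\rho_z(v)\ge-C\big(|\rho(z)|\,\|v\|^2+|\partial\rho_z(v)|\,\|v\|\big).\tag{3.2}$$
On $\partial D$ this follows by splitting $v$ into its complex tangential and normal parts. Elsewhere one compares $z$ with a nearest boundary point.

*Proof of (0.2):* Put $z_0=\varphi(0)$ and $\delta_0=\delta(z_0)$. By Cauchy's estimates we may assume that $\delta_0$ is small. Since $(-\rho_0\circ\varphi)^\varepsilon$ is superharmonic,
$$\int_\Delta(\delta\circ\varphi)^\varepsilon\le C\delta_0^\varepsilon .\tag{3.3}$$
By (3.1), $\|\varphi'\|\le C(\delta\circ\varphi)^\varepsilon$ on $\Delta_{3/4}$. Then (3.3) and the subharmonicity of $\|\varphi'\|$ give $\|\varphi'\|\le C\delta_0^\varepsilon$ on $\Delta_{1/2}$. Thus, for $s=C\delta_0^\varepsilon$, the map
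$$\tilde\varphi(\zeta)=(\varphi(\zeta/2)-z_0)/s\tag{3.4}$$
sends $\Delta$ into $B^n$.

Fix $d\ge2$ with $(d+1)\varepsilon\ge1$. Let $\tilde u(z)=\rho(z_0+sz)/\delta_0$, and let $u$ be its Taylor polynomial of degree $d$ at $0$. For every $j$, the $C^j$ norm of $\tilde u-u$ on $\{\|z\|<2\}$ is $O(s^{d+1}/\delta_0)=O(1)$. By (3.2), $u$ satisfies (1.1) with a constant $A$ independent of $\varphi$.

Diagonalizing the hermitian matrix of the coefficients of $u$, we write $u=u_p$ with $p$ admissible. By (3.3), $\int_\Delta|u\circ\tilde\varphi|^\varepsilon\le C$. Theorem 2.1 bounds the derivatives of $u\circ\tilde\varphi$ at $0$. The chain rule and Cauchy's estimates bound those of $(\tilde u-u)\circ\tilde\varphi$. This proves (0.2). ∎

*Proof of Theorem 0.3:* If $\varphi(0)=z$ and $\lambda\varphi'(0)=v$ with $\lambda>0$, then (0.2) gives $|\partial\rho_z(v)|\le C\lambda\delta(z)$ and $|\mathcal L\rho_z(v)|\le C\lambda^2\delta(z)$. Taking the infimum of $\lambda$ proves the first inequality. The second follows because $k_D$ is the integrated form of $\kappa_D$. ∎

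To get the optimal exponent in (0.3) we use a barrier, which will serve again in Section 5.

**Lemma 3.1:** *Let $g\in\operatorname{Hol}(\mathbb H,D)$ and $u=-\rho\circ g$. For $\Lambda>0$ and $0<s<t$,*
$$\frac{u(s)}s\ge\frac{1-(s/t)^2}{(1+(s/t)^2)^2}\,\frac2\pi\int_{-\pi/2}^{\pi/2}\min\Big\{\frac{u(te^{i\theta})}t,\Lambda\cos\theta\Big\}\cos\theta\,d\theta-C\Lambda^{1+\varepsilon}t^\varepsilon .$$

*Proof:* Write $\xi=\operatorname{Re}\zeta$. By (0.2) and (3.1),
$$\|\nabla u\|\le Cu/\xi,\qquad\|g'\|\le Cu^\varepsilon/\xi.\tag{3.5}$$
By (3.2), the Laplacian of $u$ is then at most $Cu^{1+\varepsilon}/\xi^2$. For $M=C\Lambda^{1+\varepsilon}$ with a suitable $C$, the function $u-M\xi^{1+\varepsilon}$ is therefore superharmonic where $u<2\Lambda\xi$. It follows that
$$w=\min\{u,\Lambda\xi\}-M\xi^{1+\varepsilon}+Mt^\varepsilon\xi$$
is superharmonic in $\mathbb H$.

This function vanishes on the imaginary axis, and is at least $\min\{u,\Lambda\xi\}$ on $|\zeta|=t$. By reflection, the harmonic measure of the half-disk $\mathbb H\cap\Delta_t$ at the point $s=\sigma t$ has density
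$$\frac2\pi\,\frac{\sigma(1-\sigma^2)\cos\theta}{|e^{2i\theta}-\sigma^2|^2}$$
on the semicircle. The lemma follows from the minimum principle and the inequality $u(s)\ge w(s)-Mt^\varepsilon s$. ∎

*Proof of (0.3):* Identify $\Delta$ with $\mathbb H$ so that $\zeta$ becomes $1$ and $\zeta'$ becomes $s=e^{-2\omega(\zeta,\zeta')}$. With $u=-\rho\circ\varphi$, we must prove $u(s)\ge cs\,u(1)$. For $s\ge1/2$ this follows from (3.5).

Also by (3.5), $u(e^{i\theta})\ge c_1u(1)$ for $|\theta|\le\pi/4$. For $s\le1/2$, apply Lemma 3.1 with $t=1$ and $\Lambda=c_2u(1)$, where $c_2\le c_1$. We get
$$u(s)/s\ge c_3\Lambda-C\Lambda^{1+\varepsilon},$$
with $c_3>0$ an absolute constant. Since $u\le\max_{\overline D}|\rho|$, the right-hand side is at least $c_3\Lambda/2$ for a small fixed $c_2$. ∎

## 4. Julia's lemma

In this section and in Proposition 5.1, $D$ is either a domain of finite type or a polydisk $\Delta^n$. In the second case $\delta(z)=1-\max|z_j|$, and in (0.4) we take $\nu_x=x$ and $a=1/2$. Then $\psi_x$ parametrizes the disk $\Delta x$ used in [A3].

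In both cases $\psi_x$ depends continuously on $x$, and
$$\delta(\psi_x(t\zeta))/t\to\operatorname{Re}\zeta\qquad(t\to0^+)\tag{4.1}$$
locally uniformly in $\mathbb H$. Every sequence $z_i\to x$ can eventually be written as
$$z_i=\psi_{x_i}(s_i),\qquad x_i\to x,\quad s_i>0,\quad s_i/\delta(z_i)\to1.\tag{4.2}$$

In a domain of finite type, $\log(-\rho)$ is Lipschitz for $k_D$ by Theorem 0.3, and $-\rho/\delta\to1$ at the boundary. In a polydisk, $\log\delta$ is Lipschitz because $\delta(z)=2/(1+e^{2k_{\Delta^n}(0,z)})$. We refer to these facts as the *Lipschitz property*.

**Theorem 4.1:** *Let $D'$ be a domain of finite type, and let $f\in\operatorname{Hol}(D,D')$ satisfy (0.5). Then $\alpha>0$ and*
$$\delta'(f(\psi_x(\zeta)))\le C\alpha\,|\zeta|^2/\operatorname{Re}\zeta\qquad(\zeta\in\mathbb H),\tag{4.3}$$
*where $C$ depends only on $D'$. There is $y\in\partial D'$ such that in each $K(x,M)$*
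$$\delta'(f(z))=O(\delta(z)),\qquad\|f(z)-y\|=O(\delta(z)^\varepsilon),$$
*where $\varepsilon$ is the exponent of Section 3 for $D'$. If $D=\Delta^n$, then also*
$$\delta'(f(z))\le C\alpha\max_{|x_j|=1}\frac{|x_j-z_j|^2}{1-|z_j|^2}\qquad(z\in\Delta^n).\tag{4.4}$$

*Proof:* Take a sequence $z_i$ realizing (0.5), written as in (4.2). By (0.3),
$$\delta'(f(\psi_{x_i}(\zeta)))\le Ce^{2k_{\mathbb H}(\zeta,s_i)}\,\delta'(f(z_i)).$$
Since $se^{2k_{\mathbb H}(\zeta,s)}\to|\zeta|^2/\operatorname{Re}\zeta$ as $s\to0^+$, we obtain (4.3). In particular $\alpha>0$.

By (3.5) and (4.3), $\|(f\circ\psi_x)'(t)\|=O(t^{\varepsilon-1})$. So $f(\psi_x(t))=y+O(t^\varepsilon)$ for some $y\in\partial D'$.

If $k_D(z,\psi_x(t))<M$ with $t\le1$, then $\delta(z)$ is comparable to $t$ by the Lipschitz property. Moreover $f(z)$ is joined to $f(\psi_x(t))$ by a path of Kobayashi length less than $M$. On this path $\delta'=O(t)$, so by (3.1) its euclidean length is $O(t^\varepsilon)$. This gives both estimates in $K(x,M)$.

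Finally, any two points of $\Delta^n$ lie on a complex geodesic. Hence (0.3) gives
$$\delta'(f(z))\le2C\,\frac{\delta'(f(z_i))}{\delta(z_i)}\,e^{2[k_{\Delta^n}(z,z_i)-k_{\Delta^n}(0,z_i)]}.$$
By [A3, Proposition 1.2], the upper limit of the exponential is at most the maximum in (4.4). ∎

*Remark 4.1:* If $D$ is convex, then $k_D(z_0,z)\ge\frac12\log(1/\delta(z))-C$. In that case the intrinsic hypothesis of [A3], namely $\liminf_{z\to x}[k_D(z_0,z)-k_{D'}(z_0',f(z))]<+\infty$, implies (0.5).

## 5. The Julia-Wolff-Carathéodory theorem

The functions in Theorem 0.4 are not holomorphic, so Lindelöf's principle does not apply to them. Instead we rescale along the normal, as is done for convex domains in [A-F]. The necessary compactness comes from Theorem 0.2.

**Proposition 5.1:** *Under the hypotheses of Theorem 4.1,*
$$-\rho'(f(\psi_x(t\zeta)))/t\to\alpha\operatorname{Re}\zeta\qquad(t\to0^+)$$
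*locally uniformly in $\mathbb H$. Furthermore, $\delta'(f(z))/\delta(z)$ has restricted $K$-limit $\alpha$ at $x$.*

*Proof:* Put $u=-\rho'\circ f\circ\psi_x$. By (4.3) and (3.5), the functions $u(t\zeta)/t$ are locally bounded and equicontinuous. Let $U$ be their limit along some sequence $t_m\to0$. By (0.5) and (4.1), $U\ge\alpha\operatorname{Re}\zeta$.

Suppose the inequality is strict at some point. Multiplying the $t_m$ by a constant, we can put this point on the unit semicircle. Then
$$I=\frac2\pi\int_{-\pi/2}^{\pi/2}\min\{U(e^{i\theta}),(\alpha+1)\cos\theta\}\cos\theta\,d\theta>\alpha .$$
Take $z_i=\psi_{x_i}(s_i)$ realizing (0.5). Apply Lemma 3.1 to $f\circ\psi_{x_i}$, with $s=s_i$, $t=t_m$ and $\Lambda=\alpha+1$. Let first $i\to\infty$ and then $m\to\infty$. Dominated convergence gives $\alpha\ge I$, a contradiction. This proves the first assertion.

By (4.1), it follows that $\delta'(f(z))/\delta(z)\to\alpha$ along $z=\psi_x(\zeta)$ as $\zeta\to0$ non-tangentially. The Lipschitz property in $D$ and $D'$ extends this to all restricted sequences. ∎

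*Proof of Theorem 0.4:* The positivity of $\alpha$, the $K$-limit and part (i) are contained in Theorem 4.1 and Proposition 5.1. By Theorem 0.3,
$$|\partial\rho'_{f(z)}(df_zv)|\le C\delta'(f(z))\,\kappa_D(z;v),\qquad|\mathcal L\rho'_{f(z)}(df_zv)|\le C\delta'(f(z))\,\kappa_D(z;v)^2 .$$
Combine these with the corresponding bounds for $\rho$, with $\kappa_D(z;\nu_x)\le1/\delta(z)$, and with Theorem 4.1. It follows that the functions in (ii)–(v) are $K$-bounded.

Let $z_i$ be a restricted sequence, and let $v_i\ne0$ be arbitrary vectors. Choose $\varphi_i\in\operatorname{Hol}(\Delta,D)$ with $\varphi_i(0)=z_i$ and $\varphi_i'(0)=v_i/(2\kappa_D(z_i;v_i))$. Set
$$h_i=\frac{\alpha\,\rho\circ\varphi_i-\rho'\circ f\circ\varphi_i}{\delta(z_i)}.$$
By (i) and Theorem 0.2, applied to $\varphi_i$ and to $f\circ\varphi_i$, both terms of $h_i$ are bounded in $C^3(\overline{\Delta_{1/2}})$. Let $h$ be any subsequential $C^2$ limit of the $h_i$.

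By (3.4), $\varphi_i\to x$ uniformly on $\Delta_{1/2}$. Since $\alpha$ is an unrestricted lower limit, we get $h\ge0$. On the other hand, $h(0)=0$ by (i). Therefore
$$\frac{\partial h}{\partial\zeta}(0)=0,\qquad\frac{\partial^2h}{\partial\zeta\,\partial\bar\zeta}(0)\ge0 .$$
As the $v_i$ were arbitrary, these are (iv) and (v).

Taking $v=\nu_x$ in (iv) gives (ii), because $2\,\partial\rho_x(\nu_x)=1$. The same choice in (v) shows that the upper limit in (iii) is at most $0$. Finally, (3.1) gives $\|df_z\nu_x\|=O(\delta(z)^{\varepsilon-1})$ in Korányi regions. By (3.2) and (ii), the function in (iii) is there bounded below by $-C\delta(z)^\varepsilon$. This proves (iii). ∎

*Remark 5.1:* In (ii) one cannot replace $\partial\rho'_{f(z)}$ by $\partial\rho'_y$. Let
$$D'=\{(z,w)\mid|z|^6+|w-z^2|^2<1\},\qquad f(\zeta)=\left(\Big(\frac{1-\zeta}2\Big)^{1/3},\ \frac{1+\zeta}2+\Big(\frac{1-\zeta}2\Big)^{2/3}\right).$$
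The domain $D'$ is of finite type, and along $f$ we have $|z|^6+|w-z^2|^2=(1+|\zeta|^2)/2$. So $f\colon\Delta\to D'$ satisfies (0.5) at $1$, with $y=(0,1)$ and $\nu_y=(0,1)$. The second component of $f'(t)$ is nevertheless unbounded as $t\to1^-$.

## 6. Maps defined in a polydisk

Section 5 of [A3] treats maps from a polydisk into a strongly convex domain, and ends with a remark on strongly pseudoconvex targets. Theorem 4.1 and Proposition 5.1 give the boundary limit and the dilation for every target of finite type. We conclude with the partial derivatives.

**Theorem 6.1:** *Let $D'$ be a domain of finite type, and let $f\in\operatorname{Hol}(\Delta^n,D')$ satisfy (0.5) at $x\in\partial\Delta^n$. Then each function*
$$g_j(z)=2\,\partial\rho'_{f(z)}\Big(\frac{\partial f}{\partial z_j}(z)\Big)$$
*is $K$-bounded, and has a restricted $K$-limit $\beta_j\bar x_j$ at $x$. Here $\beta_j\ge0$, $\beta_j=0$ if $|x_j|<1$, and $\beta_1+\dots+\beta_n=\alpha$.*

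*Proof:* By Theorems 0.3 and 4.1, $g_j(z)=O(\delta(z)/(1-|z_j|))$ in Korányi regions. So $g_j$ is $K$-bounded, and it has $K$-limit $0$ if $|x_j|<1$.

After permuting and rotating the coordinates we may assume $x=(1,\dots,1,x'')$, with $x''\in\Delta^{n-h}$. Put $\chi(\zeta)=(2-\zeta)/(2+\zeta)$, and define on $\mathbb H^h\times\Delta^{n-h}$
$$U_t(\zeta_1,\dots,\zeta_h,z'')=-\frac1t\,\rho'\big(f(\chi(t\zeta_1),\dots,\chi(t\zeta_h),z'')\big).$$
These functions are locally uniformly bounded by (4.4). So are their derivatives, by (0.2) applied to small affine disks. Take any $C^\infty_{\rm loc}$ limit along a sequence $t\to0$, and let $U$ be its restriction to $z''=x''$.

By (0.5) and Proposition 5.1,
$$U\ge\alpha\min_j\operatorname{Re}\zeta_j,\qquad U(\zeta,\dots,\zeta)=\alpha\operatorname{Re}\zeta .$$
Hence on the diagonal the numbers $2\,\partial U/\partial\zeta_j$ are real and non-negative, and their sum is $\alpha$.

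Now take $b\in(0,+\infty)^h$ and identify $\mathbb H$ with $\Delta$ through $\chi$. By (4.4), the map $\zeta\mapsto f(\chi(b_1\zeta),\dots,\chi(b_h\zeta),x'')$ satisfies (0.5) at $1\in\partial\Delta$, with some lower limit $\alpha(b)$. Proposition 5.1, applied with $D=\Delta$, gives
$$U(b_1\zeta,\dots,b_h\zeta)=\alpha(b)\operatorname{Re}\zeta .$$
In particular $\alpha(b)$ is smooth in $b$. Differentiate at $b=(1,\dots,1)$, and recall that $\partial U/\partial\zeta_j$ is real on the diagonal. We find
$$2\,\frac{\partial U}{\partial\zeta_j}(\zeta,\dots,\zeta)=\frac{\partial\alpha}{\partial b_j}(1,\dots,1)=:\beta_j,$$
which depends neither on $\zeta$ nor on the chosen limit $U$.

Finally, let $z^i$ be a restricted sequence, with $k_{\Delta^n}(z^i,\psi_x(\xi_i))\to0$, and put $t_i=|\xi_i|$. Every subsequence has a further one along which $U_{t_i}$ converges and $\xi_i/t_i\to\zeta\in\mathbb H$. In the coordinates defining $U_{t_i}$, the points $z^i$ then tend to $(\zeta,\dots,\zeta,x'')$. Since $\chi'(0)=-1$, we conclude that $g_j(z^i)\to\beta_j$ for $j\le h$. ∎
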